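\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Dynamical Mordell--Lang for rational skew products]{The dynamical Mordell--Lang conjecture for rational skew products over a non-invertible base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal complex projective surface and $f:X\dashrightarrow X$ a dominant rational map which is semi-conjugate to a selfmap of degree at least $2$ of a curve. We prove the dynamical Mordell--Lang conjecture for $f$. In particular, the conjecture holds for every dominant skew product $(t,y)\mapsto (g(t),h(t,y))$ with $g,h$ rational and $\deg (g)\geq 2$. There is no condition on the degree of $h$, on the critical points or on the degenerate fibers. We also prove the conjecture for curves in every dimension, for triangular rational maps and for fibered maps which are regular on the generic fiber, when the base map has degree at least $2$ and the orbit in the base is infinite. The main step is to show that an orbit which meets a curve infinitely often has a tail that can be continued indefinitely backwards over a suitable $p$-adic field.
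\end{abstract}
\maketitle

\section{Introduction}

A central problem in Arithmetic Dynamics is to describe the times at which an orbit visits a subvariety. The dynamical Mordell--Lang conjecture of Ghioca and Tucker \cite{ghioca-tucker}, extended to rational maps, predicts that in characteristic $0$ these times form a finite union of arithmetic progressions. For linear maps this is the Skolem--Mahler--Lech theorem. We refer to the book \cite{bgt-book} for the history of the problem.

The conjecture was proven by Bell \cite{bell} for automorphisms of affine varieties, and by Bell, Ghioca and Tucker \cite{bgt} for \'etale endomorphisms. These proofs interpolate the orbit by $p$-adic analytic functions. For a ramified map, the usual way to do so requires a prime modulo which the orbit eventually avoids the critical locus, and such primes are hard to find. Benedetto, Ghioca, Kurlberg and Tucker \cite{bgkt} found them for some coordinatewise maps. Ghioca and Xie \cite{ghioca-xie} treated skew products which are linear on the fibers. By different methods, Xie \cite{xie} proved the conjecture for all polynomial endomorphisms of $\mathbb{A}^2$ over $\overline{\mathbb{Q}}$.

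There has been much recent activity on the case of curves. Xie, Yang and Zheng \cite{xie-yang-zheng} treated split maps $(t,y)\mapsto (g(t),h(y))$ on the product of an affine curve and a projective curve, and split maps are studied further by Zhang \cite{zhang}. Yang and Zheng \cite{yang-zheng} used local heights for a class of polarized maps, and endomorphisms of $\mathbb{G}_m\times \mathbb{A}^1$ are the subject of \cite{gm}. These results do not cover general rational skew products. Such a map is ramified along the fibers, its critical points move with the base point, and it usually has points of indeterminacy. In this paper we settle the conjecture for all of them, provided that the base map is not invertible.

{\bf Notation.} Varieties are irreducible and defined over $\mathbb{C}$, unless stated otherwise. The indeterminacy locus of a rational map $f:X\dashrightarrow X$ is denoted by $I(f)$. The orbit of a point $x$ is \emph{well-defined} if the points $x_0=x$, $x_{n+1}=f(x_n)$ never belong to $I(f)$. For a closed subset $V\subset X$ we then put
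\[
R(x,V)=\{n\geq 0:~x_n\in V\}.
\]
An arithmetic progression is a set $\{a+bm:~m\geq 0\}$ with integers $a,b\geq 0$, so a single integer counts as one. We write $\pi :(X,f)\rightarrow (B,g)$ to mean that $\pi :X\dashrightarrow B$ is a dominant rational map with $\pi \circ f=g\circ \pi$.

Our main result is the following.

\begin{theorem}\label{TheoremMain}
Let $X$ be a normal projective variety, $B$ a smooth projective curve, and $\pi :(X,f)\rightarrow (B,g)$, where $f$ is a dominant rational map and $\deg (g)\geq 2$. Let $x\in X$ have a well-defined orbit.

1) {\bf Surfaces.} If $\dim (X)=2$, then $R(x,V)$ is a finite union of arithmetic progressions for every closed subset $V\subset X$.

2) {\bf Curves in any dimension.} Assume that $\pi$ is a morphism with connected fibers, that $I(f)$ is contained in finitely many fibers, and that $\pi (x)$ is not preperiodic for $g$. Then $R(x,V)$ is a finite union of arithmetic progressions for every closed subset $V\subset X$ of dimension at most $1$.
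\end{theorem}

{\bf Remark.} The degree of $f$ on the fibers may be smaller than, equal to, or larger than $\deg (g)$. For example, part 1) applies to
\[
f(t,y)=\Big(t^2+1,\ \frac{y^2+t}{ty^2+1}\Big)
\]
on $\mathbb{P}^1\times \mathbb{P}^1$. Here both degrees are $2$, and $f$ has points of indeterminacy over $t=\pm 1$.

For triangular maps we can allow $I(f)$ to dominate the base.

\begin{theorem}\label{TheoremTriangular}
Let $F$ be a rational selfmap of $(\mathbb{P}^1)^N$ of the form
\[
F(u_1,\ldots ,u_N)=(f_1(u_1),f_2(u_1,u_2),\ldots ,f_N(u_1,\ldots ,u_N)),
\]
where $\deg (f_1)\geq 2$. Let $x$ have a well-defined orbit, and assume that its first coordinate is not preperiodic for $f_1$. Then $R(x,C)$ is a finite union of arithmetic progressions for every curve $C\subset (\mathbb{P}^1)^N$.
\end{theorem}

The local ingredient is the next result. It needs neither smoothness nor any hypothesis on ramification. Instead, the orbit is required to be indexed by all of $\mathbb{Z}$.

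\begin{theorem}\label{TheoremTwoSided}
Let $p\geq 3$, let $L$ be a finite unramified extension of $\mathbb{Q}_p$, and let $\mathcal{O}$ be its ring of integers. Let $\mathcal{X}$ be a separated scheme of finite type over $\mathcal{O}$, $\mathcal{X}^o\subset \mathcal{X}$ an open subscheme, and $f:\mathcal{X}^o\rightarrow \mathcal{X}$ an $\mathcal{O}$-morphism. Let $z_n\in \mathcal{X}^o(\mathcal{O})$, $n\in \mathbb{Z}$, satisfy $f(z_n)=z_{n+1}$. Then for every closed subscheme $V\subset \mathcal{X}_L$, the set $\{n\geq 0:~z_n\in V(L)\}$ is a finite union of arithmetic progressions.
\end{theorem}

{\bf Main idea for the proof of Theorem \ref{TheoremMain}.}

Suppose that a curve $C_0$ contains infinitely many points of the orbit. Following these points backwards gives a tower of curves
\[
\cdots \dashrightarrow C_2\dashrightarrow C_1\dashrightarrow C_0,
\]
all of geometric genus at most $1$ by Faltings' theorem. Since $\deg (g)\geq 2$, this bound on the genus forces the branch points of every projection $C_k\rightarrow B$ to be postcritical for $g$.

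After passing to an iterate, we choose a prime at which the base orbit falls into the residue disc $D$ of a suitable fixed point of $g$. We have no control over the critical locus of $f$ at this prime. However, the restriction on branch points shows that the relevant component of each $C_k$ over $D$ is unramified, and hence is a copy of $D$. So the $p$-adic points of this component of $C_0$ lift to every level of the tower, without any extension of the field. A tail of the orbit therefore extends to a two-sided orbit, and Theorem \ref{TheoremTwoSided} applies.

\begin{remark}
We add some comments on the method and its scope.

1) Several ingredients come from earlier work. The use of integral points to steer a one-dimensional orbit into a chosen periodic residue class is in \cite{bgkt}, see also \cite{ghioca-xie}. Backward sequences of curves through the orbit are used in \cite{xie, yang-zheng}. The proof of Theorem \ref{TheoremTwoSided} adapts the rescaling argument of \cite{bgt} and the difference operator argument of Poonen \cite{poonen}. The new points are the construction of the two-sided orbit and its use in place of \'etaleness.

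2) All the data are defined over a finitely generated field. Hence Theorems \ref{TheoremMain} and \ref{TheoremTriangular} hold over any algebraically closed field of characteristic $0$.

3) We do not prove the conjecture for all surface maps. Our argument says nothing about maps without an invariant fibration, or about the case $\deg (g)=1$. The latter contains the problem of zeros of second order linear recurrences with polynomial coefficients. In dimension at least $3$ we treat curves only.
\end{remark}

{\bf Organisation of the paper.} Section 2 collects facts about curves and $p$-adic discs. Section 3 proves Theorem \ref{TheoremTwoSided}. In Section 4 we construct the tower and locate its branch points. Theorems \ref{TheoremMain} and \ref{TheoremTriangular} are proven in Section 5, and two consequences are given in Section 6.

\section{Curves and $p$-adic discs}

\subsection{Rational and integral points}
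Let $A$ be a finitely generated integral domain of characteristic $0$, with fraction field $K$. We use two classical theorems.

{\bf Faltings' theorem} (\cite[Chapter VI]{faltings}). A smooth projective geometrically irreducible curve over $K$ with infinitely many $K$-points has genus at most $1$.

{\bf Siegel's theorem}, in the form due to Lang \cite{lang}. Let $\mathcal{Y}$ be a separated $A$-scheme of finite type. Assume that $\mathcal{Y}_K$ is the complement of at least $3$ geometric points in a smooth projective geometrically irreducible curve. Then $\mathcal{Y}(A)$ is finite.

\begin{lemma}\label{LemmaPrime}
Assume that $A$ is smooth over $\mathbb{Z}$. Let $\mathcal{B}$ be a smooth projective curve over $A$ with geometrically irreducible fibers, $g:\mathcal{B}\rightarrow \mathcal{B}$ a finite $A$-morphism, and $\alpha ,t_0\in \mathcal{B}(A)$. Assume that $g(\alpha )=\alpha$, that $g^{-2}(\alpha )$ has at least $3$ points over $\overline{K}$, and that the points $t_n=g^n(t_0)$ are distinct.

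Then there are a prime $p$, a finite unramified extension $L$ of $\mathbb{Q}_p$ with ring of integers $\mathcal{O}$, and an embedding $A\subset \mathcal{O}$, such that $t_n\equiv \alpha \pmod p$ for all large $n$.
\end{lemma}
\begin{proof}
If every section $t_n$ were disjoint from $\alpha$, then every $t_n$ would be disjoint from $g^{-2}(\alpha )$. This contradicts Siegel's theorem. So there are a maximal ideal $\mathfrak{m}\subset A$ and an $n_0$ with $t_{n_0}\equiv \alpha \pmod{\mathfrak{m}}$. Since $\alpha$ is fixed, the congruence holds for all $n\geq n_0$.

Let $\mathcal{O}$ be the ring of Witt vectors of the finite field $A/\mathfrak{m}$, and let $p$ be its residue characteristic. By smoothness, the completion of $A$ at $\mathfrak{m}$ is $\mathcal{O}[[u_1,\ldots ,u_s]]$ for some $s\geq 0$, and $A$ injects into it. A non-zero power series has a closed nowhere dense zero set in $(p\mathcal{O})^s$. As $A$ is countable, Baire's theorem gives a point of $(p\mathcal{O})^s$ at which no non-zero element of $A$ vanishes. Evaluation at this point is an embedding $A\subset \mathcal{O}$ with $A\cap p\mathcal{O}=\mathfrak{m}$.
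\end{proof}

\subsection{The postcritical set}
Let $g:B\rightarrow B$ have degree at least $2$, so that $B$ has genus $0$ or $1$. It is classical that $g$ has infinitely many periodic points. We put
\[
P(g)=\{g^n(c):~c\mbox{ is a critical point of }g,~n\geq 1\},
\]
without taking any closure. If $b\notin P(g)$, then all iterates of $g$ are unramified over $b$. Also $P(g^r)\subset P(g)$ for all $r\geq 1$. Let $S(g)$ be the set of periodic points in $P(g)$. This set is finite, since each critical orbit contains at most one cycle.

\begin{lemma}\label{LemmaBackward}
If $b_0,b_1,\ldots \in P(g)$ and $g(b_{j+1})=b_j$ for all $j$, then $b_0\in S(g)$.
\end{lemma}
\begin{proof}
Write $b_j=g^{n_j}(c_j)$ with $c_j$ critical. Some critical point $c$ equals $c_j$ for infinitely many $j$, and for these $j$ we have $b_0=g^{j+n_j}(c)$. The exponents are unbounded, so $b_0$ occurs twice in the orbit of $c$. Hence it is periodic.
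\end{proof}

\subsection{Covers of a disc}
Let $L$ be a finite unramified extension of $\mathbb{Q}_p$ with ring of integers $\mathcal{O}$. We use the following algebraic model of the open unit disc:
\[
D=\operatorname{Spec}\big(\mathcal{O}[[T]][1/p]\big).
\]
By the Weierstrass preparation theorem, $D$ is the spectrum of a principal ideal domain and its closed points have residue fields finite over $L$. Moreover, $D(\overline{L})$ is the set of $T\in \overline{L}$ with $|T|<1$. The next fact is well known.

\begin{lemma}\label{LemmaDisc}
Let $U\rightarrow D$ be a connected finite \'etale cover of degree less than $p$. If $U(L)\neq \emptyset$, then $U\rightarrow D$ is an isomorphism.
\end{lemma}
\begin{proof}
The Galois closure of the cover has degree $m$ prime to $p$. It is therefore tamely ramified over the prime ideal $(p)$ of $\mathcal{O}[[T]]$. Let $L'=L(p^{1/m})$, with ring of integers $\mathcal{O}'$. By Abhyankar's lemma, the normalisation of $\mathcal{O}'[[T]]$ in $U_{L'}$ is unramified in codimension $1$. By purity of the branch locus it is finite \'etale over $\mathcal{O}'[[T]]$ (see \cite[Expos\'e X]{sga1} for both results). Since $\mathcal{O}'[[T]]$ is complete and local, this cover is split by an unramified extension of $\mathcal{O}'$.

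Thus $U$ is dominated by $D_{L''}$ for a finite Galois extension $L''/L$. The cover $D_{L''}\rightarrow D$ is connected, with group $\operatorname{Gal}(L''/L)$. So $U=D_{L_1}$ for an intermediate field $L_1$. The existence of an $L$-point forces $L_1=L$.
\end{proof}

\subsection{Orbits contained in curves}

\begin{lemma}\label{LemmaCurveOrbit}
Let $x$ have a well-defined orbit under a rational selfmap $f$ of a projective variety. Assume that the Zariski closure $Z$ of the orbit has dimension at most $1$. Then $R(x,V)$ is a finite union of arithmetic progressions for every closed subset $V$.

If the orbit is infinite, then there is an $r\geq 1$ such that for each large $a$, the points $x_{a+mr}$, $m\geq 0$, lie in the smooth locus of one irreducible curve.
\end{lemma}
\begin{proof}
The case of a finite orbit is clear, so assume that the $x_n$ are distinct. Let $\Gamma _1,\ldots ,\Gamma _s$ be the components of $Z$ of dimension $1$. Each contains infinitely many points of the orbit, so $f$ maps $\Gamma _i\setminus I(f)$ onto a dense subset of some $\Gamma _{\sigma (i)}$. For large $n$, the point $x_n$ lies on exactly one component $\Gamma _{i(n)}$, and is a smooth point of it. Then $i(n+1)=\sigma (i(n))$, so $i(n)$ is eventually periodic. Each $\Gamma _i$ either lies in $V$ or meets $V$ in a finite set, and both claims follow.
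\end{proof}

\section{Two-sided orbits}

In this section we prove Theorem \ref{TheoremTwoSided}. We write $\mathcal{O}\langle T\rangle$ for the ring of power series in $T=(T_1,\ldots ,T_N)$ whose coefficients tend to $0$.

\subsection{Reduction to a polydisc}
The reductions $\overline{z}_n$ modulo $p$ form an orbit indexed by $\mathbb{Z}$ in a finite set. Such an orbit is periodic, so there is an $\ell \geq 1$ with $\overline{z}_{n+\ell}=\overline{z}_n$ for all $n\in \mathbb{Z}$. We may treat each residue class modulo $\ell$ separately. After shifting the indices, it is enough to consider the points $z_{m\ell}$.

Embed an affine neighbourhood of $\overline{z}_0$ in $\mathbb{A}^N_{\mathcal{O}}$ so that $z_0$ is the origin. Then $z_{m\ell}\in p\mathcal{O}^N$ for all $m$. The map $f^{\ell}$ is defined near $\overline{z}_0$ and fixes this point. Its coordinates are restrictions of quotients of polynomials whose denominators do not vanish at $\overline{z}_0$. Expanding them gives $F\in \mathcal{O}[[T]]^N$ with $F(z_{m\ell})=z_{(m+1)\ell}$. In particular $F(0)\in p\mathcal{O}^N$. Put
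\[
G(T)=p^{-1}F(pT),\qquad w_m=p^{-1}z_{m\ell}\in \mathcal{O}^N.
\]
Then $G\in \mathcal{O}\langle T\rangle ^N$, and $G(w_m)=w_{m+1}$ for all $m\in \mathbb{Z}$.

The reduction of $G$ modulo $p$ is an affine map, which need not be invertible. The affine selfmaps of a finite dimensional vector space over a finite field form a finite monoid. Hence there is an $r\geq 1$ such that the iterates of $G$ satisfy
\begin{equation}\label{EquationIdempotent}
G^{2r}\equiv G^r\pmod{p\,\mathcal{O}\langle T\rangle ^N}.
\end{equation}

\subsection{Interpolation}
Let $\Phi$ be the $\mathcal{O}$-linear operator $h\mapsto h\circ G^r$ on $\mathcal{O}\langle T\rangle$. By (\ref{EquationIdempotent}), the operator $\Phi ^2-\Phi$ takes values in $p\,\mathcal{O}\langle T\rangle$.

Fix $h\in \mathcal{O}\langle T\rangle$ and $0\leq i<r$, and put $a(m)=h(w_{i+mr})$. Let $c_j$ be the $j$-th forward difference of this sequence at $m=0$. Since $w_i=G^{jr}(w_{i-jr})$, we have
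\[
c_j=\big((\Phi -1)^jh\big)(w_i)=\big(\Phi ^j(\Phi -1)^jh\big)(w_{i-jr})=\big((\Phi ^2-\Phi )^jh\big)(w_{i-jr})\in p^j\mathcal{O}.
\]
This is where the backward orbit replaces the invertibility of $G$ modulo $p$.

For integers $m\geq 0$, Newton's formula gives
\[
a(m)=\sum _{j\geq 0}\frac{c_j}{j!}\,m(m-1)\cdots (m-j+1).
\]
We have $v_p(j!)\leq j/(p-1)\leq j/2$, so $c_j/j!\rightarrow 0$. The right hand side is therefore a power series in $m$ whose coefficients tend to $0$. By Strassmann's theorem, it either vanishes identically or has finitely many zeros in $\mathbb{Z}_p$.

We apply this to $h(T)=Q(pT)$, where $Q\in \mathcal{O}[T]$ runs through finitely many equations of $V$ in the chosen chart. It follows that the set $\{m\geq 0:~z_{(i+mr)\ell}\in V(L)\}$ is finite or contains every $m\geq 0$. This proves Theorem \ref{TheoremTwoSided}. \qed

\section{Backward towers of curves}

Throughout this section we keep the hypotheses of part 2) of Theorem \ref{TheoremMain}. We put $d=\deg (g)$ and $t_n=\pi (x_n)=g^n(t_0)$. The points $t_n$ are distinct.

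\subsection{Finiteness on the general fiber}

\begin{lemma}\label{LemmaFinite}
There are a non-empty Zariski open set $B^o\subset B$ and an integer $\delta$ such that $f$ is regular on $X^o=\pi ^{-1}(B^o)$, and every fiber of $f:X^o\rightarrow X$ has at most $\delta$ points.
\end{lemma}
\begin{proof}
Choose $B^o$ so that $f$ is regular on $X^o$, and let $b\in B^o$ be very general. The fibers $X_b$ and $X_{g(b)}$ are irreducible of the same dimension, and $f_b:X_b\rightarrow X_{g(b)}$ is surjective because $f$ is dominant. Both fibers are isomorphic, as abstract schemes, to the geometric generic fiber of $\pi$. In particular they have the same Picard number.

The pullback $f_b^*$ on $\mathbb{Q}$-Cartier divisors modulo numerical equivalence is injective, and so it is bijective. Thus an ample class on $X_b$ is a pullback. It follows that $f_b$ contracts no curve, that is, $f_b$ is finite.

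Since $g$ is finite, every connected component of a fiber of $f|_{X^o}$ lies in a fiber of $\pi$. Hence the closed subset of $X^o$ on which $f$ is not quasi-finite misses $X_b$. By properness of $\pi$, its image in $B^o$ is finite, and we remove this image from $B^o$. The fibers of a quasi-finite morphism of varieties have bounded cardinality, which gives $\delta$.
\end{proof}

\subsection{Construction of the tower}\label{SectionTower}
Let $C\subset X$ be an irreducible curve such that $R(x,C)$ is infinite. Let $K\subset \mathbb{C}$ be a finitely generated field over which $X,B,B^o,f,g,\pi$ and $x$ are defined. We fix a non-principal ultrafilter on the non-negative integers which contains $R(x,C)$. A statement holds \emph{for almost all $n$} if it holds on a member of this ultrafilter.

We construct irreducible curves $C_0=C,C_1,C_2,\ldots$ such that for each $k$,
\begin{equation}\label{EquationReturn}
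x_{n-k}\in C_k\quad \mbox{for almost all }n.
\end{equation}
Suppose that $C_k$ is given. All but finitely many points of the orbit lie in $X^o$. So for almost all $n$, the point $x_{n-k-1}$ lies in $(f|_{X^o})^{-1}(C_k)$. This set has dimension at most $1$ by Lemma \ref{LemmaFinite}. One of its irreducible components contains $x_{n-k-1}$ for almost all $n$, and we let $C_{k+1}$ be its closure.

By (\ref{EquationReturn}), each $C_k$ dominates $B$, and $f$ maps $C_{k+1}$ dominantly to $C_k$. Each $C_k$ has a dense set of $K$-points, so it is defined over $K$. By Faltings' theorem, its normalisation $\widetilde{C}_k$ has genus at most $1$. The maps $\pi$ and $f$ induce finite morphisms over $K$
\[
\pi _k:\widetilde{C}_k\rightarrow B,\qquad \varphi _k:\widetilde{C}_{k+1}\rightarrow \widetilde{C}_k,
\]
which satisfy
\begin{equation}\label{EquationTower}
\pi _k\circ \varphi _k=g\circ \pi _{k+1},\qquad \deg (\varphi _k)\leq \delta .
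\end{equation}
We do not need any bound on the degrees of the $\pi _k$.

\subsection{Branch points}

\begin{lemma}\label{LemmaBranch}
For every $k$, all branch points of $\pi _k$ belong to $P(g)$.
\end{lemma}
\begin{proof}
Suppose that $\pi _k$ is ramified at a point $P$, and that $b=\pi _k(P)\notin P(g)$. For $j\geq 1$ let $\varphi =\varphi _k\circ \cdots \circ \varphi _{k+j-1}$. By (\ref{EquationTower}) we have $\pi _k\circ \varphi =g^j\circ \pi _{k+j}$, and so
\[
\deg (\varphi )=d^j\deg (\pi _{k+j})/\deg (\pi _k).
\]
The map $g^j$ is unramified over $b$. Hence at every $Q\in \varphi ^{-1}(P)$ the ramification indices satisfy
\[
e_{\pi _{k+j}}(Q)=e_{\pi _k}(P)\,e_{\varphi}(Q)\geq 2e_{\varphi}(Q)\geq e_{\varphi}(Q)+1.
\]
Summing over $Q$, we find that the ramification divisor of $\pi _{k+j}$ has degree at least $\deg (\varphi )$. Since $\widetilde{C}_{k+j}$ has genus at most $1$, the Riemann--Hurwitz formula bounds this degree by $2\deg (\pi _{k+j})$. Therefore $d^j\leq 2\deg (\pi _k)$ for all $j$. This is impossible because $d\geq 2$.
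\end{proof}

\section{Proofs of the main results}

\subsection{Proof of part 2) of Theorem \ref{TheoremMain}}
The points $x_n$ are distinct. So we may assume that $V=C$ is an irreducible curve.

{\bf Step 1: The fixed point.} Let $B^o$ be as in Lemma \ref{LemmaFinite}. There is a periodic cycle of $g$ which avoids the finite set $S(g)\cup (B\setminus B^o)$. Let $r$ be its length and $\alpha$ one of its points. It suffices to prove the result for $f^r$ and each of the starting points $x_0,\ldots ,x_{r-1}$. We replace $f,g,\delta$ by $f^r,g^r,\delta ^r$, and $B^o$ by $\bigcap _{0\leq i<r}g^{-i}(B^o)$. We then have
\[
g(\alpha )=\alpha ,\qquad \alpha \in B^o,\qquad \alpha \notin P(g).
\]
In particular, $g$ is unramified at $\alpha$, and $g^{-2}(\alpha )$ consists of $d^2\geq 4$ points.

If $R(x,C)$ is finite there is nothing to prove. Otherwise we form the tower of Subsection \ref{SectionTower}, choosing $K$ so that $\alpha$ and all points of $S(g)$ are $K$-rational.

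{\bf Step 2: The prime.} By spreading out, we find a finitely generated ring $A$, smooth over $\mathbb{Z}$ and with fraction field $K$, over which the following hold.

a) $B$ extends to a smooth projective curve $\mathcal{B}$, and $g$ to a finite selfmap of $\mathcal{B}$. The points $t_0$, $\alpha$ and those of $S(g)$ extend to sections.

b) $g$ is \'etale along $\alpha$, and $\alpha$ is disjoint from the sections in $S(g)$.

c) $\pi$ extends to a projective morphism $\mathcal{X}\rightarrow \mathcal{B}$. There is an open subscheme $\mathcal{B}^o$ containing $\alpha$ such that $f$ extends to a morphism from $\mathcal{X}^o=\pi ^{-1}(\mathcal{B}^o)$ to $\mathcal{X}$.

d) All primes up to $\max \{2,\delta ,\deg (\pi _0)\}$ are invertible in $A$.

These are finitely many conditions, and none of them involves the curves $C_k$ for $k\geq 1$. Lemma \ref{LemmaPrime} gives an embedding $A\subset \mathcal{O}\subset L$ such that $t_n\equiv \alpha \pmod p$ for all large $n$. By d), we have $p>\max \{2,\delta ,\deg (\pi _0)\}$. We extend the embedding to $\overline{K}\subset \overline{L}$, and from now on we work over $\mathcal{O}$ and $L$. Lemmas \ref{LemmaBackward} and \ref{LemmaBranch} concern points of $B(\overline{K})$, so they remain valid.

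{\bf Step 3: The tower over a disc.} The completed local ring of $\mathcal{B}_{\mathcal{O}}$ at the reduction $\overline{\alpha}$ of $\alpha$ is $\mathcal{O}[[T]]$. This gives a morphism $D\rightarrow B_L$, which identifies $D(\overline{L})$ with the set of points of $B(\overline{L})$ reducing to $\overline{\alpha}$. It induces isomorphisms of completed local rings at closed points. By b), the map $g$ induces an automorphism $g_D$ of $D$.

Let $Y_k=\widetilde{C}_{k,L}\times _{B_L}D$. This scheme is finite and flat over $D$, and its completed local rings at closed points are those of $\widetilde{C}_{k,L}$. So it is regular, and each of its finitely many connected components is integral and maps onto $D$. By (\ref{EquationTower}), the pair $(\varphi _k,g_D)$ defines a morphism
\[
\psi _k:Y_{k+1}\rightarrow Y_k
\]
over $g_D$. Because $g_D$ is an automorphism, $\psi _k$ is finite and its geometric fibers have at most $\delta$ points. It maps each component onto a component, with degree at most $\delta$.

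Fix $k$. For almost all $n$, the point $x_{n-k}$ is a smooth point of $C_k$ and $t_{n-k}\in D(L)$. We may thus regard $x_{n-k}$ as a point of $Y_k(L)$. Let $U_k$ be the component of $Y_k$ which contains $x_{n-k}$ for almost all $n$. Then
\[
U_k(L)\neq \emptyset ,\qquad \psi _k(U_{k+1})=U_k.
\]

{\bf Step 4: Each $U_k\rightarrow D$ is an isomorphism.} We first show that it is \'etale. Suppose that it is ramified at $Q_0\in U_k(\overline{L})$. By surjectivity, we can choose points $Q_j\in U_{k+j}(\overline{L})$ with $\psi _{k+j}(Q_{j+1})=Q_j$. Ramification indices multiply under composition, and $g_D$ is an automorphism. Therefore $U_{k+j}\rightarrow D$ is ramified at $Q_j$ for every $j$.

Let $b_j\in D(\overline{L})\subset B(\overline{L})$ be the image of $Q_j$. Then $b_j$ is a branch point of $\pi _{k+j}$, so $b_j\in P(g)$ by Lemma \ref{LemmaBranch}. Moreover $g(b_{j+1})=b_j$. By Lemma \ref{LemmaBackward}, we get $b_0\in S(g)$. But $b_0$ reduces to $\overline{\alpha}$, which contradicts b). So all the maps $U_k\rightarrow D$ are \'etale.

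The degree of $U_0\rightarrow D$ is at most $\deg (\pi _0)<p$, so this map is an isomorphism by Lemma \ref{LemmaDisc}. If $U_k\rightarrow D$ is an isomorphism, then $U_{k+1}\rightarrow D$ has degree at most $\delta <p$, and Lemma \ref{LemmaDisc} applies again. The claim follows by induction. In particular, every $\psi _k:U_{k+1}\rightarrow U_k$ is an isomorphism over $L$.

{\bf Step 5: The two-sided orbit.} Fix $a$ such that $x_a\in U_0(L)$ and $t_n\in D(L)$ for all $n\geq a$. By Step 4, there are points $y_k\in U_k(L)$ with $y_0=x_a$ and $\psi _k(y_{k+1})=y_k$ for all $k\geq 0$. Let $z_{-k}$ be the image of $y_k$ in $X(L)$, and put $z_n=x_{a+n}$ for $n\geq 0$.

Since $\mathcal{X}$ is projective, $X(L)=\mathcal{X}(\mathcal{O})$. For all $n\in \mathbb{Z}$ the point $\pi (z_n)$ reduces to $\overline{\alpha}$, so $z_n\in \mathcal{X}^o(\mathcal{O})$. The map $f$ is regular at these points, and by construction $f(z_n)=z_{n+1}$. By Theorem \ref{TheoremTwoSided}, the set $\{n\geq 0:~x_{a+n}\in C\}$ is a finite union of arithmetic progressions. Hence so is $R(x,C)$. \qed

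\subsection{Proof of part 1) of Theorem \ref{TheoremMain}}
We may assume that $V\neq X$ and that the $x_n$ are distinct. Let $X'$ be the normalisation of the graph of $\pi$. Since $X$ is a normal surface, $X'\rightarrow X$ is an isomorphism outside a finite subset of $X$. A tail of the orbit avoids this subset, and so lifts to a well-defined orbit in $X'$. Thus we may assume that $\pi$ is a morphism.

Let $X\rightarrow B'\rightarrow B$ be the Stein factorisation. The field $\mathbb{C}(B')$ is the algebraic closure of $\mathbb{C}(B)$ in $\mathbb{C}(X)$, so it is preserved by $f^*$. This gives a selfmap $g'$ of $B'$ lying over $g$, and comparing degrees shows that $\deg (g')=\deg (g)$. Thus we may also assume that $\pi$ has connected fibers.

If $\pi (x)$ is preperiodic, then the orbit lies in finitely many fibers, and Lemma \ref{LemmaCurveOrbit} applies. Otherwise part 2) applies, because $I(f)$ is a finite set and $\dim (V)\leq 1$. \qed

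\subsection{Proof of Theorem \ref{TheoremTriangular}}
We may assume that $R(x,C)$ is infinite. Let $\rho _i$ be the projection onto the first $i$ coordinates, and let $F_i=(f_1,\ldots ,f_i)$. The points $\rho _i(x_n)$ form a well-defined infinite orbit of $F_i$. Let $Z_i$ be its Zariski closure. We prove by induction that $\dim (Z_i)=1$. The case $i=N$ then gives the theorem, by Lemma \ref{LemmaCurveOrbit}.

The case $i=1$ is clear. Assume that $i<N$ and $\dim (Z_i)=1$. By Lemma \ref{LemmaCurveOrbit}, there are $a\geq 0$ and $r\geq 1$ such that all the points $\rho _i(x_{a+mr})$ are smooth points of one irreducible curve $\Gamma$. We can choose $a$ so that $a+mr\in R(x,C)$ for infinitely many $m$.

Let $B$ be the normalisation of $\Gamma$. The map $F_i^r$ induces a selfmap $g$ of $B$. The first coordinate is non-constant on $B$ and semi-conjugates $g$ to $f_1^r$. Hence $\deg (g)=\deg (f_1)^r\geq 2$. The map $F_{i+1}^r$ is regular at the points $\rho _{i+1}(x_{a+mr})$. So it induces a rational selfmap $f$ of the surface $B\times \mathbb{P}^1$, lying over $g$, for which these points form a well-defined orbit.

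If $f$ is not dominant, then a tail of this orbit lies on a curve. If $f$ is dominant, we apply part 1) of Theorem \ref{TheoremMain} to the preimage of $\rho _{i+1}(C)$ in $B\times \mathbb{P}^1$. The return set is infinite, so it contains an infinite arithmetic progression.

In both cases there are $a'\geq 0$ and $r'\geq 1$ such that the points $\rho _{i+1}(x_{a'+mr'})$ lie in a closed set of dimension $1$. Up to finitely many points, the whole orbit of $F_{i+1}$ consists of their images under $F_{i+1}^j$ for $0\leq j<r'$. Therefore $\dim (Z_{i+1})=1$. \qed

\section{Extensions and applications}

\subsection{Quotients of fibered maps}
The invariant fibration only needs to exist on a generically finite cover.

\begin{corollary}
Let $X',X$ be normal projective surfaces with dominant rational selfmaps $f',f$, and let $q:X'\rightarrow X$ be a surjective morphism with $q\circ f'=f\circ q$. Assume that $f'$ is semi-conjugate to a selfmap of degree at least $2$ of a curve. Then for every $x\in X$ with a well-defined orbit and every closed $V\subset X$, the set $R(x,V)$ is a finite union of arithmetic progressions.
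\end{corollary}
\begin{proof}
We may assume that the orbit is infinite. Choose $a$ such that $x_n$ avoids the finite set $q(I(f'))$ for all $n\geq a$, and choose $x'\in q^{-1}(x_a)$. By induction, the orbit of $x'$ is well-defined and $q((f')^n(x'))=x_{a+n}$. Now apply part 1) of Theorem \ref{TheoremMain} to $x'$ and $q^{-1}(V)$.
\end{proof}

\subsection{Non-linear recurrences}
Theorem \ref{TheoremMain} gives a Skolem--Mahler--Lech theorem for first order rational recurrences whose coefficients are driven by a non-invertible rational function.

\begin{corollary}
Let $g\in \mathbb{C}(t)$ have degree at least $2$, and let $h\in \mathbb{C}(t,y)$. Let $(t_n)$ and $(y_n)$ be sequences of complex numbers satisfying
\[
t_{n+1}=g(t_n),\qquad y_{n+1}=h(t_n,y_n),
\]
where no denominator vanishes. Then for every $Q\in \mathbb{C}[t,y]$, the set $\{n\geq 0:~Q(t_n,y_n)=0\}$ is a finite union of arithmetic progressions.
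\end{corollary}
\begin{proof}
The points $(t_n,y_n)$ form a well-defined orbit of the selfmap $(g,h)$ of $\mathbb{P}^1\times \mathbb{P}^1$. If $h$ depends on $y$, then this map is dominant, and part 1) of Theorem \ref{TheoremMain} applies. Otherwise the image of the map is a curve, and Lemma \ref{LemmaCurveOrbit} applies.
\end{proof}

\end{document}
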